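\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}

\newcommand\de{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{Configuration spaces detect Whitehead torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two lens spaces of any dimension, and more generally two spherical space forms, are isometric if their configuration spaces of $n$ points are homotopy equivalent for infinitely many $n$. The reason is general. If a homotopy equivalence between closed oriented smooth manifolds with finite fundamental group lifts to equivalences of their configuration spaces, then its Whitehead torsion has finite order, and so vanishes when the group is cyclic. We also find, for every $n$, closed manifolds that are distinguished by their configuration spaces, but not by those of at most $n$ points.
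\end{abstract}

\maketitle

\section{Introduction}

Let $F_n(M)$ be the space of ordered $n$-tuples of distinct points of a closed manifold $M$. Longoni and Salvatore \cite{LS} discovered that its homotopy type is not determined by that of $M$: it tells the lens space $L_{7,1}$ from $L_{7,2}$. These two manifolds are classically distinguished by their torsion. This leads to the following question, whose first half is raised at the end of \cite{LS} in dimension three.

\begin{Que}
Do the homotopy types of configuration spaces classify lens spaces up to homeomorphism? More generally, do they detect the Whitehead torsion of a homotopy equivalence?
\end{Que}

Most invariants of $F_n(M)$ are of no help. Its loop space \cite{Le} and its stable homotopy type \cite{AK} depend only on the homotopy type of $M$. For simply connected $M$ so do its real homotopy type \cite{CW,I1} and a range of its Postnikov sections \cite{I2}. On the other hand Miller \cite{Mil} extended the Massey product computation of \cite{LS} to all three-dimensional lens spaces, and Evans-Lee and Saveliev \cite{ES} used it to separate further pairs. The closest earlier result is due to Naef and Safronov \cite{NS}. They show that if a homotopy equivalence preserves the compactification of $F_2$ together with its boundary, then the Dennis trace of its torsion vanishes in $H_1(LM,M)$, where $LM$ is the free loop space. For a lens space this group is finite, whereas the Whitehead group is usually infinite.

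We show that, for finite fundamental groups, configurations of many points see the whole torsion up to elements of finite order, and that no boundary structure is needed. Let $f\colon M\to N$ be a homotopy equivalence of closed oriented smooth manifolds of dimension at least three with finite fundamental group. \emph{If for infinitely many $n$ the map $f^n\colon F_n(M)\to N^n$ can be deformed to a homotopy equivalence $F_n(M)\to F_n(N)$, then the Whitehead torsion of $f$ has finite order} (Theorem~\ref{thm:wh}). The equivalences need not respect permutations or the maps forgetting points. For quotients of spheres we need not even be given $f$. \emph{Two spherical space forms of the same dimension $d\ge3$, for example two lens spaces, are isometric if and only if $F_n(M)\simeq F_n(N)$ for infinitely many $n$} (Theorem~\ref{thm:forms}).

The proof compares the bundles $F_{n+1}\to F_n$, whose fibers are punctured manifolds. A Ramsey argument makes an equivalence of configuration spaces fiber preserving after profinite completion. By the index theorem of Dwyer, Weiss and Williams \cite{DWW}, each of the two bundles trivializes the same fiberwise Euler characteristic. The idea of comparing two such trivializations in the homology of the free loop space comes from \cite{NS}; we use it in families and keep the circle action. The difference is a cycle of essential loops which can be moved continuously out of the way of every configuration of $n$ points. We prove that such a cycle must vanish to higher and higher order as $n$ grows. It follows that part of the $p$-adic logarithm of the torsion is divisible by every power of $p$, and this is enough.

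Finally we treat unordered configuration spaces, and we show that many points are really needed: \emph{for every $n$ there are closed manifolds with $F_m(M)\simeq F_m(N)$ for all $m\le n$, but for no large $m$} (Theorem~\ref{thm:sharp}).

\section{Configuration spaces and their universal coverings}
\label{sec:conf}

Throughout, $M$ and $N$ are closed connected oriented smooth manifolds of the same dimension $d\ge3$, with finite nontrivial fundamental groups. We put
\[
G=\pi_1M,\qquad \omega=\sum_{g\in G}g,\qquad R=\Z G/(\omega).
\]
No nonzero element of $R$ is fixed by left multiplication by $G$, nor by right multiplication. All maps forgetting points are denoted by $\pr$.

For a finite set $A$ of integers let $F_A(M)\subset M^A$ be the space of configurations labelled by $A$. Its fundamental group is $G^A$, with factors denoted by $G_a$. Its universal covering is the complement in $\widetilde M^A$ of the codimension $d$ submanifolds $\{x_b=gx_a\}$, for $a<b$ and $g\in G$. By the Hurewicz and Thom isomorphisms
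\[
\pi_d(M^A,F_A(M))=\bigoplus_{a<b}\Z G,
\]
and $G^A$ acts on the summand $(a,b)$ by $\xi\mapsto g_b\xi g_a^{-1}$. We call the boundaries of the basis elements \emph{meridians}. They generate the kernel $\Pi$ of $\pi_{d-1}F_A(M)\to\pi_{d-1}M^A$. A map $S^d\to\widetilde M$ has the same degree at all points, so the image of $\pi_dM^A$ lies in $\bigoplus\Z\omega$. We obtain an equivariant surjection
\[
\lk=(\lk_{ab})\colon \Pi\longrightarrow\bigoplus_{a<b}R_{ab},\qquad R_{ab}=R,
\]
compatible with forgetting points. Observe that the kernel of $\lk$ is the subgroup of $G^A$-invariants of $\Pi$, and that $R_{ab}$ is the subgroup of the direct sum fixed by all $G_c$ with $c\ne a,b$.

It is convenient to keep one point fixed. For a finite set $I$ of positive integers put $I_+=I\cup\{0\}$, and let $X_I\subset F_{I_+}(M)$ be the subspace where $x_0$ is a base point $*$. We write $X_n$ when $I=\{1,\dots,n\}$. The fiber of the bundle $X_{I\cup i}\to X_I$ over $x$ is
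\[
M_x=M\setminus\{x_a\mid a\in I_+\}.
\]
The kernel of $\pi_{d-1}X_I\to\pi_{d-1}M^I$ is again generated by meridians, and $\lk$ is defined on it.

Fix a metric on $M$ with injectivity radius greater than $1$, a unit vector field $v$ on $M\setminus *$, and a unit vector $v(*)$. For $x\in X_I$ let $10\,\ep(x)$ be the minimum of $1$ and of the distances between the points $x_a$, $a\in I_+$. To \emph{insert} a new point next to $x_a$ is to place it at $\exp(\ep(x)v(x_a))$. A \emph{cluster map} $c\colon X_I\to X_{I'}$ is a composite of insertions; it is a section of $\pr$. To \emph{park} a point is to insert it next to $x_0$. The cluster map which parks all the new points is denoted by $s$. Up to homotopy over $X_I$ it does not depend on the order of parking, since the configuration spaces of a punctured ball are connected.

\begin{Def}\label{def:adm}
Let $f\colon M\to N$ be a map of degree prime to $|G|$ inducing isomorphisms on $\pi_q$ for $q<d$. We use it to identify $\pi_1N$ with $G$. A map $\phi\colon X_I\to F_{I_+}(N)$ is \emph{admissible} if
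\begin{itemize}
\item[(a)] for each $a\in I_+$, the $a$-th coordinate of $\phi$ is homotopic to $x\mapsto f(x_a)$ on the $(d-1)$-skeleton of $X_I$;
\item[(b)] for some lift of $\phi$ to universal coverings there are central units $z_{ab}\in R$ such that $\lk_{ab}\circ\phi_*=z_{ab}\,\lk_{ab}$ for all $a<b$ in $I_+$.
\end{itemize}
We say that $f$ is \emph{admissible} if for all $m,n\ge1$ there is an admissible map on $X_n$ whose units $z_{ab}$ are all congruent to each other modulo $m$.
\end{Def}

Let $\phi$ be an admissible map on $X_{I'}$ and $c\colon X_I\to X_{I'}$ a cluster map. Then $\pr\circ\phi\circ c\colon X_I\to F_{I_+}(N)$ is admissible with the same units. Indeed $c$ is a section of $\pr$, and it sends a small meridian to a sphere which is nullhomotopic in $M^{I'}$.

\begin{Prop}\label{prop:lift}
Let $f\colon M\to N$ be a homotopy equivalence. Suppose that for infinitely many $n$ there is a homotopy equivalence $h\colon F_n(M)\to F_n(N)$ which, as a map to $N^n$, is homotopic to $f^n$ on the $(d-1)$-skeleton. Then $f$ is admissible.
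\end{Prop}

\begin{proof}
The map $h$ has a $G^n$-equivariant lift to universal coverings, and it identifies the two groups $\Pi$. By the observation above it induces an automorphism of $\bigoplus R_{ab}$ preserving each summand. A bimodule automorphism of $R$ is multiplication by a central unit $z_{ab}$. The ring $R/m$ is finite. By Ramsey's theorem we can therefore choose, for $n$ large, as many labels as we like among which all $z_{ab}$ agree modulo $m$. Rename them $0,1,2,\dots$ in order, fix $x_0=*$, park the other points in the source and forget them in the target. The resulting map is admissible.
\end{proof}

For quotients of spheres no assumption on $h$ is needed. Suppose that $\widetilde M$ and $\widetilde N$ are homotopy spheres. By obstruction theory every isomorphism $\pi_1M\cong\pi_1N$ is induced by a map $f\colon M\to N$, whose degree can be changed by any multiple of $|G|$. The degree is prime to $|G|$, because both fundamental classes generate $H_d(G)\cong\Z/|G|$.

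\begin{Prop}\label{prop:bare}
Suppose that $\widetilde M$ and $\widetilde N$ are homotopy spheres and that $F_n(M)\simeq F_n(N)$ for infinitely many $n$. Then there is an isomorphism $\pi_1M\cong\pi_1N$ such that every map $f$ inducing it is admissible.
\end{Prop}

\begin{proof}
Let $h$ be such an equivalence with $n\ge5$. Put $G'=\pi_1N$ and let $\theta\colon G^n\to G'^n$ be the induced isomorphism, so that $|G|=|G'|$. Here $\Pi$ is the whole group $\pi_{d-1}$. Hence $h$ induces a $\theta$-equivariant isomorphism $\bigoplus R_{ab}\to\bigoplus R'_{ab}$. Taking traces, we see that $\theta$ preserves the function
\[
\delta(g)=\mathrm{tr}(1)-\mathrm{tr}(g)=\sum_{a<b}\#\{u\in G\mid g_bu\ne ug_a\}.
\]
A pair contributes $0$ if $g_a=g_b$ is central, and at least $|G|/2$ otherwise. It contributes $|G|$ if $g_a\ne g_b$ and one of the two is central. Let $l$ be the largest number of coordinates of $g$ equal to one central element. Then $\delta(g)=0$ for $l=n$, and $\delta(g)=(n-1)|G|$ for $l=n-1$. In all other cases $\delta(g)$ is larger: it is at least $l(n-l)|G|$ for $2\le l\le n-2$, and at least $n(n-1)|G|/4$ for $l\le1$.

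Let $Z\subset G^n$ be the center of $G$ embedded diagonally, and define $Z'$ likewise. We have shown that $\theta$ maps $Z$ onto $Z'$ and $\bigcup_aG_aZ$ onto $\bigcup_aG'_aZ'$. A subgroup contained in the last union lies in a single $G'_aZ'$. So after permuting the points in the target we have $\theta(G_aZ)=G'_aZ'$ for all $a$. The restriction of $\theta$ to $G_a$ is then a pair
\[
(\theta_a,\lambda_a)\colon G\longrightarrow G'_a\times Z',
\]
with $\theta_a$ an isomorphism. Since $Z'$ acts trivially on $\bigoplus R'_{ab}$, the map $h$ sends $R_{ab}$ onto $R'_{ab}$, equivariantly with respect to $\theta_a$ and $\theta_b$.

There are finitely many possible pairs. As $n$ grows, one of them, say $(\vartheta,\lambda)$, therefore occurs for arbitrarily large sets $A$ of labels. Identify $G'$ with $G$ by $\vartheta$. For $a,b\in A$ the map $h$ acts on $R_{ab}$ by a central unit. As before choose labels in $A$ among which these units agree modulo $m$, and rename them $I_+$. We do this so as to leave at least $(|G|-1)|I|$ labels of $A$ unused. Let $c$ be a cluster map on $X_I$ which inserts next to each $x_a$, $a\in I$, exactly $|G|-1$ points with unused labels in $A$, and parks all remaining points.

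The map $\phi=\pr\circ h\circ c\colon X_I\to F_{I_+}(N)$ satisfies (b). Since $\lambda(g)^{|G|}=1$, it induces the standard inclusion $G^I\to G^{I_+}$ on fundamental groups. This gives (a), because a map from a $(d-1)$-complex to $N$ is determined up to homotopy by its effect on $\pi_1$.
\end{proof}

\section{Clusters}

In this section we show that an invariant with finitely many values cannot see the position of a suitably chosen cluster. Maps which replace a point by a cluster were used for a different purpose in \cite{CP}.

By a local system on a space $X$ we mean a homotopy coherent local system $\cA$ of chain complexes. We write $\Gamma(X;\cA)$ for the complex of derived sections and $\Gamma_q(X;\cA)$ for its $q$-th homology group. Pullbacks of $\cA$ are denoted by the same letter. In what follows, ``large enough'' refers to the cardinality of $I'$.

\begin{Lem}\label{lem:ramsey}
Let $q\in\Z$, and let $\cA$ be a local system on $X_I$ whose fibers are bounded below and have finite homology groups. If $I'\supset I$ is large enough, then for every $\theta\in\Gamma_q(X_{I'};\cA)$ there are $i\in I'\setminus I$ and a cluster map $c\colon X_{I\cup i}\to X_{I'}$ such that $c^*\theta=\pr^*s^*\theta$.
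\end{Lem}

\begin{proof}
Let $X'$ be the space of pairs $(x,y)$ with $x\in X_I$ and $y\in M_x$. It is identified with each $X_{I\cup i}$ and has the homotopy type of a finite complex. So the group $H=\Gamma_q(X';\cA)$ is finite, and it does not change if we replace $\cA$ by a high Postnikov truncation. We may thus assume that $\cA$ is bounded.

Put $A=I'\setminus I$. For $b\in A$ let $e_b\colon X_{I'}\to X_{I'}$ forget the point $x_b$ and then park it. Up to homotopy over $X_I$ these maps are commuting idempotents. We claim that there is $m\ge1$, independent of $A$, such that
\begin{equation}\label{eq:poly}
\prod_{b\in T}(1-e_b^*)=0\ \text{ on }\Gamma_q(X_{I'};\cA)\qquad\text{whenever } T\subset A,\ |T|>m.
\end{equation}
The fiber of $X_{I'}\to X_I$ is $F_A(M_x)$, and $M_x$ is connected, oriented and noncompact. A theorem of Church, Ellenberg and Farb (\cite[Theorem~6.4.3]{CEF}, see also \cite[\S1.1]{MW}) says that $H_w(F_A(M_x);\Z)$ is spanned by classes which come from configurations of at most $2w$ points by adding the other points at infinity. Such a class is fixed by all but at most $2w$ of the $e_b$. Hence for $|T|>2w$ the operator $\prod_{b\in T}(1-e_b)$ kills $H_w(F_A(M_x);\Z)$. By the Serre spectral sequence and the universal coefficient theorem, $\Gamma_q(X_{I'};\cA)$ has a finite filtration whose quotients involve this homology only for $w$ below a bound independent of $A$. So the operator in \eqref{eq:poly} is nilpotent when $|T|$ is large. Being idempotent, it is zero.

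For nonempty $J\subset A$ let $c_J\colon X'\to X_{I'}$ be the following cluster map. It gives $y$ the label $\min J$, inserts the other points of $J$ next to $y$ so that they lie in increasing order along a geodesic, and parks the points of $A\setminus J$. Put $c_\emptyset=s\circ\pr$. Sliding points along the geodesic gives $c_J\simeq\bigl(\prod_{b\notin J}e_b\bigr)\circ c_A$ over $X_I$. Therefore
\[
c_J^*\theta=\sum_{T\subset J}\delta(T),\qquad\text{where}\quad
\delta(T)=c_A^*\prod_{b\in T}(1-e_b^*)\prod_{b\in A\setminus T}e_b^*\,\theta\in H,
\]
and $\delta(T)=0$ for $|T|>m$. If $A$ is large enough, Ramsey's theorem provides a subset $J$ of cardinality $m!\,|H|$ such that for $T\subset J$ the element $\delta(T)$ depends only on $|T|$. For $1\le l\le m$ the number $\binom{|J|}{l}$ is divisible by $|H|$. Thus $c_J^*\theta=\delta(\emptyset)=c_\emptyset^*\theta$.
\end{proof}

We also need a nonlinear version. A connected space is \emph{$\pi$-finite} if it has finitely many nonzero homotopy groups, all finite.

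\begin{Lem}\label{lem:nonlin}
Fix $I$, a $\pi$-finite space $Y$ and $m\ge0$, and let $I'\supset I$ be large enough. Let $\theta\colon X_{I'}\to Y$ be any map that kills the kernel of $\pi_1X_{I'}\to\pi_1X_I$. Then there is a cluster map $c\colon X_{I''}\to X_{I'}$, with $I\subset I''$ and $|I''\setminus I|=m$, such that $\theta c$ factors up to homotopy through $\pr\colon X_{I''}\to X_I$.
\end{Lem}

\begin{proof}
We first prove the same statement for a class $\theta\in H^q(X_{I'};\pi)$, where $\pi$ is a system of finite abelian groups on $X_I$. We use induction on $m$, the case $m=0$ being trivial. Choose $I\subset I_1\subset I'$ with $I_1$ large enough for $m-1$, and $I'$ large enough for Lemma~\ref{lem:ramsey} over $X_{I_1}$. That lemma gives $c\colon X_{I_1\cup i}\to X_{I'}$ with $c^*\theta=\pr^*\theta_1$ for a class $\theta_1$ on $X_{I_1}$. By induction there is $c_1\colon X_{I_2}\to X_{I_1}$, with $|I_2\setminus I|=m-1$, such that $c_1^*\theta_1$ comes from $X_I$. The insertions which make up $c_1$ also define $c_1'\colon X_{I_2\cup i}\to X_{I_1\cup i}$. The maps $\pr\circ c_1'$ and $c_1\circ\pr$ differ only by the scale $\ep$, so they are homotopic over $X_I$. Hence $(cc_1')^*\theta$ comes from $X_I$.

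Now we use induction on the top degree $q$ in which $Y$ has homotopy, for all $m$ at once. The case $q\le1$ holds by hypothesis. For $q\ge2$ we first compose with a cluster map, keeping $I'$ as large as we wish, so that the map to the previous Postnikov section of $Y$ factors through $X_I$. Then $\theta$ is a section of the pullback to $X_{I'}$ of a fibration over $X_I$ with fiber $K(\pi_qY,q)$. This fibration has the section $\theta s$. So $\theta$ is classified by an element of $H^q(X_{I'};\pi)$, where $\pi$ is one of the finitely many systems on $X_I$ with fiber $\pi_qY$. The first part applies.
\end{proof}

\section{Essential loops}

Fix a prime $p$ and an integer $j\ge1$, and put $k=\Z/p^j$. Chains will have coefficients in $k$. Let $LY$ be the free loop space of $Y$ and $L_0Y$ the subspace of nullhomotopic loops. The complex
\[
\Lambda(Y)=C_*(LY,L_0Y)
\]
has a circle action and is functorial in $Y$. It is the chain complex of the space of essential loops.

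The complexes $\Lambda(M_x)$ form a local system on $X_I$. Their homology groups are finite, since $M_x$ is equivalent to a finite complex with finite fundamental group. For $I\subset I'$, the parking map and the inclusions $M_{s(x)}\subset M_x$ define an equivariant map
\[
r\colon\Gamma(X_{I'};\Lambda(M_x))\longrightarrow\Gamma(X_I;\Lambda(M_x)).
\]
The next result says that essential loops cannot keep out of the way of too many points.

\begin{Prop}\label{prop:zero}
For every $I$ and $q$, the map $r$ is zero on homology in degree $q$ if $I'$ is large enough.
\end{Prop}

\begin{proof}
We use twice the following form of Poincar\'e duality.

\begin{Lem}\label{lem:dual}
Let $V\to X$ be a bundle of compact manifolds $V_x$, let $P\to V$ be a fibration with restriction $P_x$ over $V_x$, and let $\beta\in\Gamma_q(X;C_*(P_x))$. Suppose that, over the space of pairs $(x,y)$ with $y$ in the interior of $V_x$, the pullback of $\beta$ lifts to a section of $C_*(P|_{V_x\setminus y})$. Then $\beta$ comes from $\Gamma_q(X;C_*(P|_{\de V_x}))$.
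\end{Lem}

\begin{proof}
Apply Poincar\'e--Lefschetz duality to $V_x$, with coefficients in the chains on the fibers of $P$. It says that the natural map
\[
C_*(P_x,P|_{\de V_x})\longrightarrow\Gamma\bigl(y\in\mathrm{int}\,V_x;\ C_*(P_x,P|_{V_x\setminus y})\bigr)
\]
is a quasi-isomorphism. Take sections over $X$. The image of $\beta$ vanishes on the right by hypothesis, and so it vanishes on the left.
\end{proof}

For $a\in I_+$ let $P^a_x$ be the space of essential loops in $M_x$ which start at distance at most $\ep(x)$ from $x_a$. Like $M_x$, this space shrinks when points are added to $x$. So $r$ is also defined for the local systems $C_*(P^a_x)$.

Let $\Phi_x$ be either $\Lambda(M_x)$ or $C_*(P_x^a)$, and let $\alpha\in\Gamma_q(X_{I'};\Phi)$. Apply Lemma~\ref{lem:ramsey} to the image $\theta$ of $\alpha$ in $\Gamma_q(X_{I'};\pr^*\Phi)$. We have $s^*\theta=r\alpha$, while $c^*\theta$ is the image of $c^*\alpha$ under $\Phi_{c(x,y)}\to\Phi_{(x,y)}\to\Phi_x$. For $I'$ large enough we conclude the following.
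\begin{itemize}
\item[$(*)$] Over the space of pairs $(x,y)$ with $x\in X_I$ and $y\in M_x$, the pullback of $r\alpha$ lifts to a section of $\Phi_{(x,y)}$.
\end{itemize}

\begin{Lem}\label{lem:one}
If $I'$ is large enough, the image of $r$ in $\Gamma_q(X_I;\Lambda(M_x))$ is contained in the image of $\bigoplus_{a\in I_+}\Gamma_q(X_I;C_*(P^a_x))$.
\end{Lem}

\begin{proof}
Let $V_x\subset M_x$ be the complement of the open balls of radius $\ep(x)$ about the points $x_a$. Let $P_x$ be the space of essential loops in $M_x$ starting in $V_x$, fibered over $V_x$ by the starting point. Then $C_*(P_x)\simeq\Lambda(M_x)$. For $y$ in the interior of $V_x$ the inclusion $V_x\setminus y\subset M_x\setminus y$ is a homotopy equivalence, so $\Lambda(M_x\setminus y)\to\Lambda(M_x)$ factors naturally through $C_*(P|_{V_x\setminus y})$. Now apply $(*)$ and Lemma~\ref{lem:dual}, and note that $P|_{\de V_x}\subset\coprod_aP^a_x$.
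\end{proof}

It remains to deal with loops which start near a puncture. This is where we use that they are essential.

\begin{Lem}\label{lem:two}
Let $a\in I_+$. If $I'$ is large enough, then $r\colon\Gamma_q(X_{I'};C_*(P^a_x))\to\Gamma_q(X_I;C_*(P^a_x))$ is zero.
\end{Lem}

\begin{proof}
Let $S_x$ be the unit tangent sphere at $x_a$, and let $P^a_x\to S_x$ be the fibration given by the direction of the starting point. For $u\in S_x$ put $y=\exp(2\ep u)$, where $\ep=\ep(x)$.

Choose a lift $\tilde x_a\in\widetilde M$ and let $\tilde y$ be the nearby lift of $y$. Define
$\kappa\colon\widetilde M\setminus\{\tilde x_a,\tilde y\}\to S_x$ as follows. For a unit vector $w$, the value of $\kappa$ at $\exp_{\tilde x_a}(t\ep w)$ is $w$ if $0<t\le1$, and it is the direction of
\[
(3-t)w-(t-1)u
\]
if $1\le t\le3$. This vector vanishes only for $t=2$ and $w=u$, that is, at $\tilde y$. Outside the ball of radius $3\ep$ we put $\kappa=-u$.

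Lift a loop $\gamma\in P^a_{(x,y)}$ to a path $\tilde\gamma$ starting near $\tilde x_a$. Since $\gamma$ is essential, $\tilde\gamma$ ends near a different lift of $x_a$, and hence outside this ball. So $\kappa\circ\tilde\gamma$ is a path in $S_x$ from the direction of $\gamma(0)$ to $-u$. It does not depend on the choice of $\tilde x_a$, and it is continuous in $(x,u,\gamma)$. By homotopy lifting, the inclusion $P^a_{(x,y)}\to P^a_x$ is homotopic, over the space of pairs $(x,u)$, to a map into $P^a|_{S_x\setminus u}$. Now apply $(*)$ and Lemma~\ref{lem:dual} to the bundle of spheres $S_x$, which have no boundary.
\end{proof}

Choose $I_1\supset I$ so large that, for every $a\in(I_1)_+$, Lemma~\ref{lem:two} applies to the inclusion $I\cup a\subset I_1$, where $I\cup a$ means $I$ if $a=0$. This is possible because $I\cup a$ has at most $|I|+1$ elements. Then let $I'$ be large enough for Lemma~\ref{lem:one} over $X_{I_1}$. A class over $X_{I'}$ restricts over $X_{I_1}$ to a sum of classes coming from the $P^a$. The $a$-th summand vanishes over $X_{I\cup a}$, and hence over $X_I$.
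\end{proof}

For a complex $C$ with circle action, let $C^{(j)}$ be the complex of derived equivariant maps from $S^{2j-1}$ to $C$. It receives a map from the homotopy fixed points $C^{hS^1}$.

\begin{Cor}\label{cor:zero}
If $n$ is large enough, then for every $\alpha\in\Gamma_1(X_n;\Lambda(M_x)^{hS^1})$ the value of $\alpha$ at a point of $X_n$ maps to zero in $H_1(\Lambda(M)^{(j)})$.
\end{Cor}

\begin{proof}
The cells of $\C P^{j-1}$ give a natural filtration of $H_1(C^{(j)})$ with $j$ quotients, which are subquotients of $H_1C,H_3C,\dots,H_{2j-1}C$. So a composite of $j$ equivariant maps, each vanishing on these groups, vanishes on $H_1(C^{(j)})$. By Proposition~\ref{prop:zero}, for large $n$ the map
\[
r\colon\Gamma(X_n;\Lambda(M_x))\to\Gamma(X_\emptyset;\Lambda(M_x))=\Lambda(M\setminus *)
\]
is such a composite. This map is evaluation at one point of the connected space $X_n$, followed by filling in punctures.
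\end{proof}

\section{The Chern character}
\label{sec:ch}

We recall what we need about Euler characteristics in $K$-theory. For a space $Y$ let $K(Y)$ be the $K$-theory spectrum of compact local systems of complexes of $k$-modules on $Y$. If $Y$ is connected these are the perfect $C_*(\Omega Y)$-modules, so $K(BG)=K(kG)$. Let $\Wh_k(Y)$ be the cofiber of the assembly map $Y_+\wedge K(k)\to K(Y)$.

The Hochschild complex of this category over $k$ is $C_*(LY)$ \cite{Go}, and the trace gives a natural map $K(Y)\to C_*(LY)^{hS^1}$ (see \cite{HSS}). For $Y=BG$ it is the Chern character from the $K$-theory of $kG$ to its negative cyclic homology, which lifts the Dennis trace \cite{Lo}. Since $\Lambda$ vanishes on a point, we obtain a natural map
\[
\ch\colon\Wh_k(Y)\longrightarrow\Lambda(Y)^{hS^1}.
\]
In particular we have a homomorphism
\[
\ch_j\colon K_1(kG)/{\pm G}\longrightarrow H_1(\Lambda(BG)^{(j)}).
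\]

Call a map of connected spaces a \emph{$k$-equivalence} if it induces isomorphisms on $\pi_1$ and on the $k$-homology of universal coverings. By Adams' cobar theorem it then induces a quasi-isomorphism on $C_*(\Omega Y)$. So pullback along it is an equivalence between the categories of local systems of complexes of $k$-modules, preserving the constant system and the complexes of sections. It also induces equivalences on $K$, $\Wh_k$ and $\Lambda$.

Let $E\to X$ be a fibration such that the constant system $k$ on each fiber $E_x$ is compact. These objects define a section $\chi$ of the family of spectra $\Wh_k(E_x)$, the fiberwise Euler characteristic. It is natural under pullbacks and fiberwise $k$-equivalences. For a finite simplicial complex, the filtration by skeleta and the additivity theorem give a nullhomotopy of $\chi$. We use the index theorem of Dwyer, Weiss and Williams \cite{DWW} in the following linearized form; the comparison with triangulations is in \cite{St}.

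\begin{Thm}\label{thm:dww}
For a bundle of compact smooth manifolds the section $\chi$ has a nullhomotopy whose value on each fiber is, up to homotopy, the one given by a triangulation.
\end{Thm}

Suppose that $V\to Y\leftarrow V'$ are $k$-equivalences, where $V$ and $V'$ are finite complexes and $\pi_1Y=G$. The two nullhomotopies of $\chi(Y)$ form a loop. Its image in $\pi_1\Wh_k(BG)$ is, up to sign, the image of the torsion in $K_1(kG)/{\pm G}$ of the equivalence of based complexes $C_*(\widetilde V)\simeq C_*(\widetilde V')$.

Next we show that $\ch_j$ sees part of the $p$-adic logarithm, a classical tool in the study of $K_1(\Z_pG)$ \cite{Ol}. Here $\Z_p$ is the ring of $p$-adic integers. Let $w$ be the order of the unit group of $(\Z/p^2)G$. For a unit $u$ of $\Z_pG$ the series $\log(u^w)$ converges to an element of $p^2\Z_pG$. Let $\ell_g(u)\in\Z_p$ be the sum of the coefficients in $\log(u^w)$ of the conjugates of $g$. For a representation $\rho$ over $\overline\Q_p$ we have
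\begin{equation}\label{eq:log}
w\log_p\det\rho(u)=\sum_{[g]}\ell_g(u)\,\mathrm{tr}\,\rho(g),
\end{equation}
where the sum is over conjugacy classes. Hence each $\ell_g$ is a homomorphism.

\begin{Prop}\label{prop:log}
Let $u$ be a unit of $\Z_pG$ with $\ch_j(u)=0$, and let $g\in G$ have order divisible by $p$. Then $|G|\,\ell_g(u)\equiv0\pmod{p^j}$.
\end{Prop}

\begin{proof}
Write $u^w=\exp(p^2y)$ with $y\in\Z_pG$. The series $\exp(p^2T)$ reduces to a unit of the polynomial ring $k[T]$, whose Dennis trace is its logarithmic derivative $p^2dT$. The Hochschild homology of $k[T]$ over $k$ vanishes above degree one, so $HC_1^-(k[T])$ injects into $HH_1(k[T])$. The Chern character of this unit is therefore $B(p^2T)$, where $B\colon HC_0\to HC_1^-$ is Connes' operator. Substituting $y$ for $T$, we find that the Chern character of $u^w$ in $HC_1^-(kG)$ is $B(\log(u^w))$.

Let $L_gBG$ be the component of $LBG$ given by $g$, put $C=C_*(L_gBG)$, and let $t$ generate $H^2(BS^1)$. There is an exact Gysin sequence
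\[
H_{2j}(C_{hS^1})\xrightarrow{\ t^j\cap\ }H_0(C_{hS^1})=k\xrightarrow{\ B\ }H_1(C^{(j)}).
\]
By hypothesis $B$ kills the class of $\ell_g(u)$, which is thus the value of $t^j$ on a homology class. It remains to show that $|G|\,t^j=0$ in $H^{2j}((L_gBG)_{hS^1};k)$.

The homotopy orbit space is $BH$, where $H=(C_G(g)\times\R)/\langle(g,-1)\rangle$, and $t$ is pulled back along $H\to\R/\Z$ \cite{Bu}. The identity component $H_0$ is a circle which covers $\R/\Z$ with degree equal to the order of $g$. So $t$ is divisible by $p$ on $BH_0$, and $t^j$ vanishes there modulo $p^j$. The index of $H_0$ in $H$ divides $|G|$, and the transfer gives the claim.
\end{proof}

\section{Vanishing of the torsion}

Let $f$ be as in Definition~\ref{def:adm}. Its lift $\widetilde M\to\widetilde N$ is an isomorphism on homology in degrees at most $d-2$, and both groups vanish in degree $d-1$. So it is a homology equivalence after inverting $\deg f$, and it has a torsion
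\[
\tau\in K_1(\Z[1/\deg f]\,G),
\]
well defined modulo $\pm G$. If $f$ is a homotopy equivalence this is its Whitehead torsion. For a representation $\rho$ of $G$ over $\overline\Q$ put $D(\rho)=\det\rho(\tau)\in\overline\Q^\times$. Both theorems announced in the introduction on the detection of torsion follow from the next one.

\begin{Thm}\label{thm:main}
If $f$ is admissible, then for every $\rho$ the quotient of $D(\rho)$ by any of its Galois conjugates is a root of unity.
\end{Thm}

\begin{proof}
Fix a prime $p$ dividing $|G|$ and $j\ge1$, and put $k=\Z/p^j$. Choose $n$ large enough for Corollary~\ref{cor:zero}, with $n+1$ divisible by the order of the unit group of $kG$. Consider the bundle
\[
\pr\colon E_1=F_{\{0,\dots,n+1\}}(N)\longrightarrow E_0=F_{\{0,\dots,n\}}(N),
\]
whose fiber over $x'$ is the punctured manifold $N_{x'}$. Since $R/p^j$ is finite, it has a central unit $z$ such that there are admissible maps with arbitrarily many points and with all $z_{ab}\equiv z$. Let $\cS$ be the set of admissible maps $X_{n+1}\to E_1$ with all $z_{ab}\equiv z$.

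We use Sullivan's profinite completion $Y\to\widehat Y$ \cite[\S3]{Su}, for spaces with finite fundamental group and finitely generated homotopy groups. It preserves $\pi_1$, tensors the higher homotopy groups with $\widehat\Z$, and is a $k$-equivalence. For a finite complex $X$, the set $[X,\widehat Y]$ is the cofiltered limit of the finite sets $[X,Y']$, taken over the maps from $Y$ to $\pi$-finite spaces $Y'$. It is thus a compact Hausdorff space, naturally in $X$ and $Y$.

\begin{Lem}
The closure of $\cS$ in $[X_{n+1},\widehat E_1]$ contains a map $\phi$ whose projection to $\widehat E_0$ factors up to homotopy through $\pr\colon X_{n+1}\to X_n$.
\end{Lem}

\begin{proof}
A map $\theta$ on $X_{n+1}$ factors in this way if and only if $\theta\simeq\theta\circ s\circ\pr$. For each map $E_0\to Y'$ with $Y'$ $\pi$-finite, consider the elements of the closure of $\cS$ whose projection to $Y'$ satisfies this equation. They form a directed family of closed sets. By compactness it is enough to show that none of them is empty.

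Take an admissible map $\phi'$ on $X_m$, with $m$ very large and all $z_{ab}\equiv z$. By (a), its projection to $E_0$ kills the kernel of $\pi_1X_m\to\pi_1X_n$. Apply Lemma~\ref{lem:nonlin} to its projection to $Y'$. We get $i>n$ and a cluster map $c\colon X_{\{1,\dots,n,i\}}\to X_m$ such that the projection of $\phi'c$ to $Y'$ factors through $X_n$. After renaming $i$ as $n+1$, the map $\pr\circ\phi'\circ c$ is the required element of $\cS$.
\end{proof}

Replace $\widehat E_1\to\widehat E_0$ by a fibration which receives a map of fibrations from $E_1\to E_0$. After a homotopy, $\phi$ is fiber preserving and covers a map $\bar\phi\colon X_n\to\widehat E_0$. We may assume that $\bar\phi$ sends a chosen point $x$ to the image of a point $x'\in E_0$. Let $\widehat N_{x'}$ be the fiber over $\bar\phi(x)$. By the exact homotopy sequences, $N_{x'}\to\widehat N_{x'}$ is a profinite completion. Let $\psi\colon M_x\to\widehat N_{x'}$ be the restriction of $\phi$. We compute torsions of punctured manifolds using triangulations of the complements of small open balls.

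\begin{Lem}\label{lem:fiber}
The map $\psi$ is a $k$-equivalence. The torsion $\tau_\psi\in K_1(kG)/{\pm G}$ of the resulting equivalence $C_*(\widetilde M_x)\simeq C_*(\widetilde N_{x'})$ is $\tau\cdot(1+\lambda\omega)$ for some $\lambda\in k$.
\end{Lem}

\begin{proof}
The space $M_x$ has the homotopy type of a $(d-1)$-complex. By (a), the last coordinate of every element of $\cS$ restricts on $M_x$ to a map homotopic to $f$. By continuity, the composite of $\psi$ with $\widehat N_{x'}\to\widehat N$ is homotopic to $M_x\subset M\to N\to\widehat N$. Choosing homotopies and using mapping cylinders, we obtain maps of $(d-1)$-connected pairs
\[
(M,M_x)\longrightarrow(\widehat N,\widehat N_{x'})\longleftarrow(N,N_{x'}).
\]
The groups $\pi_d$ of the outer pairs are free $\Z G$-modules on $n+1$ discs about the punctures. That of the middle pair is the completion of the one on the right. So the left map is given by a square matrix over $\widehat\Z G$. Let $U$ be its reduction to $kG$. By the Hurewicz theorem $U$ describes the map on the relative $k$-homology of universal coverings, which is concentrated in degree $d$.

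The boundary of the $a$-th disc of $M$ is a meridian $\mu_a$ of $X_{n+1}$ belonging to the pair of labels $(a,n+1)$, and likewise for $N$. Hence, up to factors in $\pm G$, the entries of $U$ modulo $\omega$ are the elements $\lk_{b,n+1}(\phi_*\mu_a)$ modulo $p^j$, where $\lk$ is extended to $\Pi\otimes\widehat\Z$. For a map in $\cS$, condition (b) says that these elements vanish for $b\ne a$ and lie in $\pm Gz$ for $b=a$. This is a closed condition on the free homotopy class of the image of $\mu_a$. So it holds for $\phi$, and $U$ is congruent modulo $\omega$ to a diagonal matrix with entries $\pm g_az$.

Now $\omega^2=|G|\omega$ and $p$ divides $|G|$, so the ideal $k\omega$ of $kG$ is nilpotent. Therefore $z$ lifts to a unit $\tilde z$ of $kG$, and
\[
U=\mathrm{diag}(\pm g_a\tilde z)\cdot(1+\omega U')
\]
for a matrix $U'$ over $k$. In particular $U$ is invertible. The first factor is trivial in $K_1(kG)/{\pm G}$, since $\tilde z^{n+1}=1$. The second is a matrix over the commutative local ring $k[\omega]$, so its class is that of its determinant, which lies in the group $1+k\omega$.

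The map $f$ is a $k$-equivalence because $p$ does not divide its degree. The five lemma shows that $\psi$ is one too. The formula follows from the multiplicativity of torsion in the exact sequences of the pairs.
\end{proof}

\begin{Lem}\label{lem:chzero}
We have $\ch_j(\tau_\psi)=0$.
\end{Lem}

\begin{proof}
Removing small balls, we may regard $X_{n+1}\to X_n$ and $E_1\to E_0$ as bundles of compact manifolds. Theorem~\ref{thm:dww} gives nullhomotopies $\nu_M$ and $\nu_N$ of their sections $\ch(\chi)$.

The map from $E_1\to E_0$ to $\widehat E_1\to\widehat E_0$ is a $k$-equivalence on bases and on fibers. It therefore induces an equivariant equivalence between the complexes of sections of $\Lambda$ of the fibers. So $\nu_N$ extends to a nullhomotopy of $\ch(\chi)$ over $\widehat E_0$. We pull it back along $\bar\phi$. By Lemma~\ref{lem:fiber} the map $\phi$ is a $k$-equivalence on fibers, so the result is a second nullhomotopy of the section $\ch(\chi)$ of $X_{n+1}\to X_n$. Together with $\nu_M$ it forms a loop, that is, a class
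\[
\alpha\in\Gamma_1(X_n;\Lambda(M_x)^{hS^1}).
\]
At the chosen point $x$ the two nullhomotopies come from triangulations. Hence the value of $\alpha$ at $x$ maps to $\pm\ch_j(\tau_\psi)$ under $M_x\subset M\to BG$. By Corollary~\ref{cor:zero} this is zero.
\end{proof}

The ring $\Z_pG$ is semilocal, so the image of $\tau$ in $K_1(\Z_pG)$ is represented by a unit $u$. Let $g$ have order divisible by $p$, and let $e$ be prime to $|G|$. Lift $\lambda$ to $\Z_p$. The logarithm of $(1+\lambda\omega)^w$ is a scalar multiple of $\omega$, and the conjugacy classes of $g$ and $g^e$ have the same size. So $\ell_g$ and $\ell_{g^e}$ agree on $1+\lambda\omega$. By Lemmas~\ref{lem:fiber} and~\ref{lem:chzero} we can apply Proposition~\ref{prop:log} to $u(1+\lambda\omega)$, and we get
\[
|G|\,\bigl(\ell_g(u)-\ell_{g^e}(u)\bigr)\equiv0\pmod{p^j}.
\]
Since $u$ does not depend on $j$, it follows that
\begin{equation}\label{eq:rat}
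\ell_g(u)=\ell_{g^e}(u)\qquad\text{whenever $p$ divides the order of $g$.}
\end{equation}

We now let $p$ vary. Identify representations with their characters and extend $D$ multiplicatively to virtual characters. Let $\sigma$ be an automorphism of $\overline\Q$. Then $D(\rho)^\sigma=D(\rho^\sigma)$, and $\rho^\sigma(g)=\rho(g^e)$ for some $e$ prime to $|G|$. Partition $G$ into classes $Q$ of elements which generate conjugate cyclic subgroups. By Artin's induction theorem there is an integer $m>0$ such that $m$ times the characteristic function $1_Q$ is a virtual character for each $Q$. Thus
\[
m(\rho-\rho^\sigma)=\sum_{Q\ne\{1\}}\xi_Q,\qquad \xi_Q=m\,1_Q\cdot(\rho-\rho^\sigma).
\]
Given $Q\ne\{1\}$, choose a prime $p$ dividing the order of its elements and embed $\overline\Q$ in $\overline\Q_p$. Then $D(\xi_Q)$ is a $p$-adic unit. By \eqref{eq:log} and \eqref{eq:rat},
\[
w\log_pD(\xi_Q)=m\sum_{[g]\subset Q}\ell_g(u)\bigl(\rho(g)-\rho(g^e)\bigr)=0.
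\]
So each $D(\xi_Q)$ is a root of unity, and hence so is $D(\rho)/D(\rho)^\sigma$.
\end{proof}

Suppose in addition that $D(\rho)$ is an algebraic unit. Its complex conjugates all have the same absolute value, which must then be $1$. By Kronecker's theorem $D(\rho)$ is a root of unity. We apply this in two situations.

\begin{Thm}\label{thm:wh}
Let $f\colon M\to N$ be a homotopy equivalence of closed connected oriented smooth manifolds of dimension $d\ge3$ with finite fundamental group $G$. Suppose that for infinitely many $n$ there is a homotopy equivalence $F_n(M)\to F_n(N)$ which, as a map to $N^n$, is homotopic to $f^n$, at least on the $(d-1)$-skeleton. Then the Whitehead torsion of $f$ has finite order. If $\Wh(G)$ is torsion free, for example if $G$ is cyclic, then $f$ is a simple homotopy equivalence.
\end{Thm}

\begin{proof}
We may assume $G\neq1$. By Proposition~\ref{prop:lift} the map $f$ is admissible. Since $\tau\in K_1(\Z G)$, all the $D(\rho)$ are algebraic units, and hence roots of unity. So a power of $\tau$ has trivial determinant in every representation, that is, it lies in $SK_1(\Z G)$. This group is finite, and $\Wh(G)$ is torsion free for cyclic $G$; see \cite{Ol}.
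\end{proof}

Let $\widetilde M$ be a homotopy sphere and $\rho$ a complex representation of $G$ without invariant vectors. The homology of $M$ with coefficients in $\rho$ vanishes, so the Reidemeister torsion $\Delta_\rho(M)\in\C^\times$ is defined up to roots of unity \cite{Mi}.

\begin{Thm}\label{thm:forms}
Suppose that $\widetilde M$ and $\widetilde N$ are homotopy spheres and that $F_n(M)\simeq F_n(N)$ for infinitely many $n$. Then, for some identification of the fundamental groups, $|\Delta_\rho(M)|=|\Delta_\rho(N)|$ for all $\rho$ without invariant vectors.

In particular, two spherical space forms of dimension $d\ge3$ which are not isometric have non homotopy equivalent configuration spaces $F_n$ for all large $n$.
\end{Thm}

\begin{proof}
Take the identification given by Proposition~\ref{prop:bare} and a map $f$ inducing it. Up to roots of unity, $D(\rho)$ is the quotient of the two Reidemeister torsions, so it does not depend on $f$. It is a unit at all primes not dividing $\deg f$. We may replace $\deg f$ by the coprime integer $\deg f+|G|$, so $D(\rho)$ is an algebraic unit. Hence it is a root of unity, which proves the first statement.

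A space form which is simply connected or of even dimension is a sphere or a projective space, and it is recognized by the order of its fundamental group. The other ones are oriented, and are given by orthogonal actions of a nontrivial group $G$ on $\R^{d+1}$ which are free on $S^d$. Suppose that two such actions have the same numbers $|\Delta_\rho|$. Let $H\subset G$ be a cyclic subgroup, and take for $\rho$ the representations induced from its nontrivial characters. We find that the two lens spaces $S^d/H$ have Reidemeister torsions of the same absolute value at all these characters. By Franz's theorem \cite[\S12]{Mi} their rotation numbers agree up to order and signs, so the two real representations of $H$ are isomorphic. Since $H$ is arbitrary, the two representations of $G$ have the same character. They are therefore orthogonally equivalent, and the space forms are isometric.
\end{proof}

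\section{Generalizations}

Theorem~\ref{thm:forms} also holds for the unordered configuration spaces $F_n(M)/\Sigma_n$. Their fundamental group is $G^n\rtimes\Sigma_n$. For $n>\max(4,|G|)$ the subgroup $G^n$ is the largest normal subgroup which does not have the alternating group $A_n$ as a composition factor. So a homotopy equivalence of unordered configuration spaces lifts to one of the ordered spaces.

The counterexample of \cite{LS} is already visible with two points. We now show that no fixed number of points detects the torsion in all dimensions.

\begin{Thm}\label{thm:sharp}
Let $n\ge2$ and let $d>n+1$ be odd. There are infinitely many pairwise $h$-cobordant closed smooth $d$-manifolds such that any two of them, $M$ and $N$, satisfy $F_m(M)\simeq F_m(N)$ for all $m\le n$ and $F_m(M)\not\simeq F_m(N)$ for all large $m$.
\end{Thm}

\begin{proof}
Note that $d\ge5$. Consider the manifolds $M$ which are $h$-cobordant to a fixed $d$-dimensional lens space with group $G=\Z/5$. Infinitely many values of $|\Delta_\rho(M)|$ occur among them \cite[\S12]{Mi}. By Theorem~\ref{thm:forms} it suffices to prove that for $m\le n$ the spaces $F_m(M)$ fall into finitely many homotopy types.

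Section~\ref{sec:conf} describes $\pi_1$ and $\pi_{d-1}$ of $F_m(M)$ in a way that does not depend on $M$. We call this description the marking. We prove by induction on $m$ that there are finitely many marked homotopy types. For $m=1$ there is one.

Let $m<n$. Since $d$ is odd, $M$ has a nowhere vanishing vector field. Inserting a point next to the first one gives a section $c$ of the bundle $F_{m+1}(M)\to F_m(M)$. The effect of $c$ on the markings does not depend on $M$. The fiber $Y$ is equivalent to a $(d-1)$-complex whose universal covering is a wedge of $(d-1)$-spheres, and it inherits a marking. Its marked homotopy type is determined by a Postnikov invariant in the finite group $H^d(G;\pi_{d-1}Y)$. We may therefore fix the marked types of $Y$ and of the base $F$. It remains to show that only finitely many based homotopy classes of classifying maps
\[
\kappa\colon F\longrightarrow B\Aut_*(Y)
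\]
occur, where $\Aut_*(Y)$ is the monoid of based self-equivalences.

By obstruction theory, the action of $\pi_0\Aut_*(Y)$ on $\pi_1Y$ and $\pi_{d-1}Y$ has finite kernel. So the markings leave finitely many possibilities for the effect of $\kappa$ on $\pi_1$. For $q\ge2$ the group $\pi_qB\Aut_*(Y)$ is finitely generated, and rationally it is built from subquotients of
\begin{equation}\label{eq:aut}
H^1(Y,*;\pi_qY\otimes\Q)\quad\text{and}\quad \mathrm{Hom}_G(\pi_{d-1}Y,\pi_{q+d-2}Y\otimes\Q).
\end{equation}
By Hilton's theorem these groups vanish unless $q\equiv1\pmod{d-2}$. On the other hand, by the Serre spectral sequence, the rational homology of $\widetilde F$ lies in the degrees $l(d-1)$ and $l(d-1)+d$ with $0\le l<m$. These are congruent to $l$ and $l+2$ modulo $d-2$, and $l+2\le n<d-1$. It follows that the obstruction groups $H^q(F;\pi_qB\Aut_*(Y))$, $q\ge2$, are finite except for $q=d-1$. In that degree a class is detected, up to finite ambiguity, by the homomorphism it induces on $\pi_{d-1}F\otimes\Q$.

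We are left to check that $\kappa_*\xi$ is rationally independent of $M$ for $\xi\in\pi_{d-1}F$. Its two components in \eqref{eq:aut} are given by the action of $\pi_1Y$ on $c_*\xi$, which is part of the marking, and by the Whitehead products $[c_*\xi,\eta]$ with $\eta\in\pi_{d-1}Y$. These products are determined by the usual infinitesimal braid relations. Namely, write $\mu_{ab}$ for a meridian belonging to the labels $a,b$, and let $y$ be the last label. Meridians with disjoint pairs of labels have zero product. Given $\mu_{ab}$ and $\mu_{ay}$, let $x_y$ and $x_b$ turn around $x_a$ on two small concentric spheres. The resulting map from $S^{d-1}\times S^{d-1}$ shows that
\[
[\mu_{ab},\mu_{ay}]=\pm[\mu_{by},\mu_{ay}],
\]
with a sign and a meridian $\mu_{by}$ which do not depend on $M$. The right hand side is a Whitehead product in $Y$. This completes the induction.
\end{proof}

Our use of Ramsey's theorem gives no reasonable bound on the number of points needed to separate two given manifolds, and it would be interesting to know how the least such number depends on their torsions. We also leave open whether configuration spaces detect the finite group $SK_1(\Z G)$, and whether Theorem~\ref{thm:wh} extends to infinite fundamental groups.

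\end{document}
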